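\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\bphi}{\bar\varphi}
\newcommand{\tphi}{\tilde\varphi}
\newcommand{\tom}{\tilde\omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Nonlinear stability of the triangular vortex lattice\\
in a two-dimensional ideal fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
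\maketitle

\begin{abstract}
Going beyond the linear theory of Tkachenko, we prove that the infinite
triangular lattice of point vortices in a rotating planar ideal fluid is
nonlinearly stable for all time, up to a space-dependent displacement.
The perturbations have small finite energy. They may change the positions and
circulations of the vortices and add nonnegative continuous vorticity, so that
the dynamics are those of the vortex--wave system. For continuous vorticity of
either sign we obtain stability over exponentially long times, and for point
vortices with mutual friction we obtain asymptotic stability. The main steps
are the construction of a relative energy in coordinates that follow the
lattice, and a coercivity estimate that allows for screening of the vortices by
the continuous vorticity.
\end{abstract}

\section{Introduction}

A rotating superfluid carries its vorticity in a triangular array of identical
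vortices. Ordered arrays of strong vortices in a weak diffuse background are
also seen in electron columns, which obey the two-dimensional Euler equations
\cite{FCFD}; see \cite{A} for a survey. In 1966 Tkachenko \cite{T1,T2} showed
that the infinite triangular lattice of point vortices is linearly stable, and
found the shear waves that bear his name. We treat the nonlinear problem. Our
main result is that \emph{the lattice is nonlinearly stable for all time under
small finite-energy perturbations of the positions, of the circulations, and of
the ambient vorticity, provided that the added vorticity is nonnegative}.

More precisely, we construct a global solution and a displacement field
$\psi(x,t)$ such that the vortices sit at the points $n+\psi(n,t)$, $n$ in the
lattice. The gradient of $\psi$ stays small in $L^2\cap L^\infty$, and the
modulated velocity $U(x+\psi(x,t),t)$ stays close in $L^2$ to that of the
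lattice. The displacement itself may be unbounded in $x$.

The static problem has recently seen much progress. Sandier and Serfaty
\cite{SS} conjectured that the triangular lattice minimizes the Coulomb
renormalized energy. Lebl\'e \cite{L} proved local minimality of the energy per
unit volume for summable completely monotone interactions, and a
computer-assisted proof of the conjecture is given in \cite{O}. An energy per
unit volume does not see localized perturbations. Closest to our work, Muratov
and Simon \cite{MS} have announced a computer-assisted Korn-type inequality for
$N$ identical charges on a torus, with constant independent of $N$. Together
with conservation of energy, this gives stability uniformly in $N$ for finitely
many identical point vortices on a compatible torus. It does not cover unequal
circulations, continuous vorticity, or the dynamics on the plane. We use none
of these results, and our proof needs no computer.

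On the dynamical side, Germain, Schwinte and Thomann \cite{GST} proved linear
stability of the analogous lattice for the lowest Landau level equation, under
simply periodic perturbations. Sigal and Tzaneteas \cite{ST} treated the
dissipative Ginzburg--Landau equations under a parity condition. The coupling
of finitely many point vortices to continuous vorticity is the vortex--wave
system of Marchioro and Pulvirenti \cite{MP}; see \cite{LM,Me} for uniqueness.
Finite vortex crystals with concentrated cores are followed over long but
finite times in \cite{D,DD}. We know of no earlier nonlinear stability theorem
for the infinite lattice on the plane, even without continuous vorticity.

Our proof is an energy--Casimir argument in the sense of Arnold \cite{Ar}. The
energies of both the lattice and the perturbed flow are infinite, because of the
vortex cores and because of the infinite area. To compare them we compose the
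perturbed solution with the modulation, as is done for periodic traveling waves
in \cite{DSSS,JZ}, so that only derivatives of $\psi$ enter the equations. We
take the modulation to be a translation near each vortex, as in the inner
variations of \cite{BBH}. The singularities then cancel exactly.

\subsection{Equations and assumptions}

We identify $\R^2$ with $\C$. Let $\Lambda=\Z+e^{i\pi/3}\Z$, let $Q$ be the
hexagonal Voronoi cell of the origin, and let $\rho=1/|Q|=2/\sqrt3$. Write
$(b_1,b_2)^\perp=(b_2,-b_1)$, $G(x)=-\frac1{2\pi}\log|x|$ and
$K=\nabla^\perp G$. In a frame rotating with angular velocity $\rho/2$,
vortices of circulation $\Gamma_n=1+\gamma_n$ at positions $z_n(t)$,
$n\in\Lambda$, and a continuous vorticity $\omega(x,t)$ evolve by
\begin{gather}
\dv U=0,\qquad \curl U=\sum_n\Gamma_n\delta_{z_n}-\rho+\omega,\label{bs}\\
\omega_t+U\cdot\nabla\omega=0,\qquad
\dot z_n=V_n:=\lim_{x\to z_n}\big(U(x)-\Gamma_nK(x-z_n)\big).\label{vw}
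\end{gather}
Here $\omega$ is the continuous part of the vorticity in the inertial frame.

Let $\bphi$ be the $\Lambda$-periodic solution of
$-\Delta\bphi=\sum_n\delta_n-\rho$ with mean zero. It is invariant under rotation
by $\pi/3$. Since $\bphi-G-\rho|x|^2/4$ is harmonic near $0$,
\begin{equation}\label{exp}
\bphi(x)=G(x)+c_0+\tfrac\rho4|x|^2+O(|x|^6).
\end{equation}
Hence $z_n=n$, $\gamma=0$, $\omega=0$, $U=\nabla^\perp\bphi$ is a steady
solution.

\subsubsection{The modulation}

Write $z_n=n+u_n$ and $\|Du\|^2=\sum_{|n-m|=1}|u_n-u_m|^2$. Let $\chi$ be the
convolution of $1_Q$ with a radial mollifier supported in $B(0,\frac14)$, and
let $\chi_n=\chi(\cdot-n)$. Then $\chi$ is even, $\sum_n\chi_n=1$, and
$\chi_n=1$ on $D_n:=B(n,\frac14)$. The supports of $\chi_n$ and $\chi_m$ meet
only if $|n-m|\le1$. Set
\[
\psi=\sum_nu_n\chi_n,\qquad X(x)=x+\psi(x).
\]
Then $X(x)=x+u_n$ on $D_n$, and
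\begin{equation}\label{grad}
\nabla\psi=\sum_{|n-m|=1}(u_n-u_m)\otimes\chi_m\nabla\chi_n,\qquad
\|\nabla\psi\|_{H^k\cap W^{k,\infty}}\le C_k\|Du\|.
\end{equation}
Fix $\delta_0>0$ such that $\|Du\|<\delta_0$ implies
$\|\nabla\psi\|_\infty\le\frac14$. In that case $X$ is a bi-Lipschitz
diffeomorphism of $\R^2$.

To match the singularities when $\gamma\ne0$, fix a radial
$\theta\in C_c^\infty(D_0)$ equal to $1$ near $0$. Then
$-\Delta(\theta G)=\delta_0-\beta$, where $\beta\in C_c^\infty(D_0)$ has integral
one (here $\delta_0$ is the Dirac mass at the origin). Set
\[
\bphi_\gamma=\bphi+\sum_n\gamma_n(\theta G)(\cdot-n),\qquad
\beta_\gamma=\sum_n\gamma_n\beta(\cdot-n).
\]

\subsubsection{Finite-energy states}

A \emph{state} is a triple $(u,\gamma,\omega)$ with the following properties.

\medskip
(H1) $\|Du\|<\delta_0$ and $\|\gamma\|_{\ell^2}\le\frac12$.

(H2) $\omega\in C^1_c(\R^2)$, and $\omega$ vanishes near each $z_n$.

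(H3) There is a solution $U$ of \eqref{bs} with
$U\circ X-\nabla^\perp\bphi_\gamma\in L^2(\R^2)$.
\medskip

\noindent
The field in (H3) is unique, since a harmonic field in $L^2$ vanishes, and it
is the one used in \eqref{vw}. The distance of a state from the lattice is
\[
d:=\|Du\|+\|U\circ X-\nabla^\perp\bphi_\gamma\|_{L^2}.
\]
A \emph{regular solution} is a curve of states, with fixed $\gamma$, that solves
\eqref{vw} and satisfies two further conditions: $u(t)-u(0)$ is $C^1$ with
values in $\ell^2$; and $\omega$ is $C^1$ in $(x,t)$, with support that is
compact and disjoint from the vortex paths on compact time intervals.

\subsection{Main results}

Let $\lambda(x)=1+\log_+\big(1/\dist(x,\{z_n\})\big)$. We measure an initial state
$(u^0,\gamma,\omega^0)$ by
\[
E_0:=d(0)^2+\|\gamma\|_{\ell^2}^2+\|\omega^0\|_{L^2}^2
+\int|\omega^0|\,\lambda\,dx .
\]
Constants $c,C,\eps_0>0$ are universal unless indicated otherwise.

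\begin{theorem}\label{main}
There are $\eps_0,C>0$ such that every initial state with $\omega^0\ge0$ and
$E_0\le\eps_0$ has a unique global regular solution, and for all $t\in\R$
\begin{gather}
\sum_{|n-m|=1}|z_n(t)-z_m(t)-(n-m)|^2
+\|U(X(\cdot,t),t)-\nabla^\perp\bphi_\gamma\|_{L^2}^2\le CE_0,\label{stab}\\
\sum_n|\dot z_n(t)|^2\le
C\big(E_0+\|\omega^0\|_{L^1}\|\omega^0\|_{L^\infty}\big).\label{vel}
\end{gather}
In particular, the vector joining any two neighboring vortices stays within
$CE_0^{1/2}$ of its lattice value for all time.
\end{theorem}

\begin{theorem}\label{signed}
There are $\eps_0,C>0$ with the following property. Let the initial state
satisfy $|\omega^0|\le1$ and $\supp\omega^0\subset B(0,R)$, $R\ge2$. Let
$\mu=\|\omega^0_-\|_{L^1}\in(0,1]$ be the mass of the negative part of
$\omega^0$. If
\[
E_T:=E_0+\mu\log\frac{R+T}\mu\le\eps_0,
\]
then there is a unique regular solution on $[-T,T]$, and $d(t)^2\le CE_T$
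there. In particular, if $E_0+\mu\log(R/\mu)\le\eps_0/2$, one may take
$T=e^{\eps_0/(2\mu)}-1$.
\end{theorem}

In a superfluid at positive temperature the vortices are subject to mutual
friction \cite{HV}. With $\gamma=0$, $\omega=0$ and a friction coefficient
$\alpha>0$, the standard model is
\begin{equation}\label{fr}
\dot z_n=V_n+\alpha V_n^\perp .
\end{equation}

\begin{theorem}\label{friction}
There are $\eps_0,C>0$, independent of $\alpha$, such that every initial state
with $\gamma=0$, $\omega=0$ and $d(0)^2\le\eps_0$ has a unique solution of
\eqref{fr} with $u-u^0\in C^1([0,\infty);\ell^2)$. It satisfies
$d(t)\le Cd(0)$, and $d(t)\to0$ as $t\to\infty$.
\end{theorem}

\begin{remark}
By Lemma \ref{pert} below, (H3) is a neutrality condition. It holds if
$\gamma=0$, $\omega=0$ and $u\in\ell^2$, and then $d\le C\|u\|_{\ell^2}$. It
holds if $u=0$, $\gamma$ has finite support and $\sum\gamma_n+\int\omega=0$,
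that is, if some vortices have shed circulation into the fluid. Net added
circulation is also allowed when it is balanced by a dilation of the lattice,
as constructed in the proof of Proposition \ref{coer}.
\end{remark}

\begin{remark}
Condition (H2) serves to give classical solutions. The smallness assumption in
Theorem \ref{main} involves neither the derivatives, nor the maximum, nor the
size of the support of $\omega^0$.
\end{remark}

\subsection{Discussion and open problems}

The continuous vorticity enters the energy in two ways. At large scales it can
screen a compression of the lattice at no cost in velocity. We control this
with the conserved enstrophy $\|\omega\|_{L^2}^2$. At small scales it couples
linearly to the logarithmic singularities. Negative vorticity can release
energy by moving very close to many vortices, and this is the source of the
logarithm in Theorem \ref{signed}. We do not know whether that theorem holds
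for all time.

It is essential to the method that the cores are points. A smooth monotone core
maximizes the energy among its rearrangements, whereas the lattice minimizes it
among nearby positions, so the energy of a lattice of smooth cores is
indefinite. We do not treat such lattices, nor perturbations of infinite
energy. We also do not prove decay in the absence of friction. Whether
nonlinear Tkachenko waves disperse remains open.

\section{Linearized stability estimates}\label{s:lin}

In this section $\gamma=0$, $\omega=0$, and $u$ has finite support. The field in
(H3) is then $U=\nabla^\perp\varphi$ with
\[
\varphi=\bphi+\sum_m\big(G(\cdot-z_m)-G(\cdot-m)\big),
\]
since the gradient of the sum is $O(|x|^{-2})$ at infinity. Let
$R_n=\varphi-G(\cdot-z_n)$, so that $V_n=\nabla^\perp R_n(z_n)$. By \eqref{exp},
\begin{equation}\label{lin}
\nabla R_n(z_n)=\frac\rho2u_n-\sum_{m\ne n}\nabla^2G(n-m)u_m+O(|u|^2)
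=\frac{\partial H}{\partial u_n}+O(|u|^2).
\end{equation}
Here we have used $b\cdot\nabla^2G(x)b'=\frac1{2\pi}\re(bb'/x^2)$ and set
\[
H(u):=\frac1{4\pi}\Big(a\sum_n|u_n|^2-\re\sum_{m\ne n}\frac{u_nu_m}{(n-m)^2}\Big),
\qquad a:=\pi\rho=\frac{2\pi}{\sqrt3}.
\]

\subsection{The dispersion relation}

The characters of $\Lambda$ are
$e_\kappa(m)=\exp(a(\bar\kappa m-\kappa\bar m))$, $\kappa\in\C/\Lambda$. Define
\[
S(\kappa)=\sum_{m\ne0}\frac{e_\kappa(m)}{m^2}\in L^2(\C/\Lambda),
\]
and let $\zeta$ and $\wp$ be the Weierstrass functions of $\Lambda$. The next
formula is, up to notation, that of Tkachenko \cite{T2}. We include a short
proof.

\begin{lemma}\label{symbol}
$S=\frac12(\wp-Z^2)$, where $Z(\kappa)=\zeta(\kappa)-a\bar\kappa$.
\end{lemma}

\begin{proof}
The periodic function $-4\pi\partial\bphi$ has $\bar\partial$-derivative
$\pi\sum\delta_n-a$. Adding $a\bar\kappa$ to it gives a meromorphic function
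with the poles and residues of $\zeta$ and with periodic derivative. This
differs from $\zeta$ by an affine function, which vanishes by \eqref{exp}.
Thus $Z=-4\pi\partial\bphi$ is periodic with mean zero, and
$\bar\partial Z=a\sum_{m\ne0}e_\kappa(m)$. Since
$\bar\partial_\kappa e_\kappa(m)=am\,e_\kappa(m)$, we get
$Z=\sum_{m\ne0}e_\kappa(m)/m$ and $\bar\partial S=aZ$.

The function $S_1=\frac12(\wp-Z^2)$ is periodic and bounded, and
$\bar\partial S_1=aZ$ off $\Lambda$. By boundedness this holds in distributions,
so $S-S_1$ is constant. Finally $S$ has mean zero, and so does $S_1$, because
$S_1(e^{i\pi/3}\kappa)=e^{-2i\pi/3}S_1(\kappa)$.
\end{proof}

\begin{lemma}\label{gap}
For $0<|\kappa|\le1/\sqrt3$, and in particular on $Q\setminus\{0\}$,
\[
a-|S(\kappa)|\ge\frac{a^2}{20}|\kappa|^2 .
\]
\end{lemma}

\begin{proof}
By symmetry, $g_l=\sum_{m\ne0}m^{-l}$ vanishes unless $6$ divides $l$. The
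$j$th hexagonal shell of $\Lambda$ has $6j$ points, at distance at least
$\sqrt3j/2$ from the origin. Computing the first two shells exactly,
\[
|g_{6j}|\le\sum_{m\ne0}|m|^{-6}\le6+\frac6{27}+\frac6{64}
+6\Big(\frac43\Big)^3\sum_{i\ge3}i^{-5}<6.5 .
\]
Put $r=a|\kappa|^2<1.21$, $y=|\kappa|^6\le\frac1{27}$,
$s_j=g_{6j}\kappa^{6j}$ and $s=\sum_{j\ge1}s_j$. The Laurent series of $\zeta$
and $\wp$ give $\kappa Z=1-r-s$ and $\kappa^2\wp=1+\sum(6j-1)s_j$. Hence
\[
2\kappa^2S=2r-r^2+\sum_{j\ge1}(6j+1-2r)s_j-s^2 .
\]
We have $|s|\le6.75y$, so $|s|^2\le1.7y$, and
$\sum_{j\ge2}(6j+1)27^{1-j}<0.51$. The last two terms are therefore bounded
together by
\[
\big(6.5(7.51-2r)+1.7\big)y\le(51-13r)\frac{r^3}{a^3}\le0.9\,r^2 .
\]
In the last step we used that $r(51-13r)$ increases on $[0,1.21]$ to a value
less than $42.7$, and that $a^3>47.7$. Since $2r-r^2>0$, we obtain
$2|\kappa|^2|S|\le2r-r^2/10$.
\end{proof}

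\begin{corollary}\label{Hpos}
$H(u)\ge c\|Du\|^2$ for all finitely supported $u$.
\end{corollary}

\begin{proof}
Let $\hat u(\kappa)=\sum u_ne_\kappa(-n)$. Since $S$ is even,
\[
4\pi H(u)=\rho\int_Q\Big(a|\hat u(\kappa)|^2
-\re\big(S(\kappa)\hat u(\kappa)\hat u(-\kappa)\big)\Big)d\kappa
\ge\rho\int_Q(a-|S|)|\hat u|^2d\kappa .
\]
Apply Lemma \ref{gap} and the bound $|e_\kappa(m)-1|\le2a|\kappa|$ for $|m|=1$.
\end{proof}

\section{Modulated energy estimates}

Let $\dot H^1$ be the space of functions with gradient in $L^2(\R^2)$, modulo
constants. Let $\dot H^{-1}=\{\dv f:f\in L^2\}$ be its dual, with norm
$\|\cdot\|_{-1}$. Compactly supported $L^2$ functions of mean zero lie in
$\dot H^{-1}$. We use Wente's inequality \cite{W,CLMS}: for
$f_1,f_2\in\dot H^1$,
\begin{equation}\label{wente}
\|\nabla f_1\cdot\nabla^\perp f_2\|_{-1}\le C\|\nabla f_1\|_{L^2}\|\nabla f_2\|_{L^2}.
\end{equation}

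\subsection{Nonlinear perturbation equations}

Define
\begin{gather*}
J=\det\nabla X=1+\dv\psi+\det\nabla\psi,\qquad A=J(\nabla X)^{-1}(\nabla X)^{-T},\\
\tom=J\,\omega\circ X,\qquad\sigma=\tom+\beta_\gamma .
\end{gather*}
On the discs $D_n$ we have $\nabla\psi=0$, $A=I$ and $J=1$. Off these discs
$\bphi_\gamma=\bphi$, and $\bphi$ is bounded with all its derivatives. We use
these two facts without further mention.

\begin{lemma}\label{pert}
Assume {\rm(H1)}, and let $\omega\in L^2$ have compact support. Then {\rm(H3)}
holds if and only if $\sigma-\rho\dv\psi\in\dot H^{-1}$. In that case
$U=\nabla^\perp\varphi$ with $\tphi:=\varphi\circ X=\bphi_\gamma+v$, where
$v\in\dot H^1$ solves
\begin{equation}\label{veq}
-\dv(A\nabla v)=F:=\dv\big((A-I)\nabla\bphi\big)+\sigma-\rho\dv\psi
-\rho\det\nabla\psi .
\end{equation}
Moreover $N:=\|Du\|+\|\nabla v\|_{L^2}$ satisfies $cd\le N\le Cd$.
\end{lemma}

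\begin{proof}
With $U=\nabla^\perp\varphi$, a change of variables turns \eqref{bs} into
\[
-\dv(A\nabla\tphi)=\sum_n\Gamma_n\delta_n-\rho J+\tom .
\]
Subtracting $-\Delta\bphi_\gamma=\sum\Gamma_n\delta_n-\rho-\beta_\gamma$ gives
\eqref{veq}. Next,
\[
\nabla v=(\nabla X)^T\big((\nabla\varphi)\circ X-\nabla\bphi_\gamma\big)
+(\nabla\psi)^T\nabla\bphi .
\]
So (H3) is equivalent to $\nabla v\in L^2$, and $N$ is comparable to $d$. By the
Lax--Milgram lemma, \eqref{veq} is solvable in $\dot H^1$ exactly when
$F\in\dot H^{-1}$. The first and last terms of $F$ lie in $\dot H^{-1}$ by
\eqref{grad} and \eqref{wente}.
\end{proof}

Accordingly, let $\Y$ be the Banach space of pairs $(u,\sigma)$, with $u$ taken
modulo constants, for which
\[
\|(u,\sigma)\|_\Y:=\|Du\|+\|\sigma\|_{L^2}+\|\sigma-\rho\dv\psi\|_{-1}<\infty,
\]
and let $\Y_0=\{u:(u,0)\in\Y\}$. Since $\|\psi\|_{L^2}\le C\|u\|_{\ell^2}$, the
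space $\ell^2$ embeds continuously in $\Y_0$.

\begin{lemma}\label{dense}
Finitely supported sequences are dense in $\Y_0$.
\end{lemma}

\begin{proof}
It suffices to approximate $u\in\Y_0$ by elements of $\ell^2$. The differences
$u_{\cdot+m}-u$, $|m|=1$, lie in $\ell^2$. Because difference operators commute,
their Fourier transforms have the form $(e_\kappa(m)-1)\hat u(\kappa)$ for a
single function $\hat u$ with $|\kappa|\hat u\in L^2(Q)$. Let $u^\eps\in\ell^2$
have Fourier transform $1_{|\kappa|>\eps}\hat u$ on $Q$. By \eqref{grad},
$\nabla\psi$ is a finite sum of convolutions of the differences with fixed
functions. Replacing $u$ by $u-u^\eps$ therefore multiplies the Fourier
transforms of both $Du$ and $\dv\psi$ by indicator functions of sets that
decrease to a null set. Dominated convergence gives $u^\eps\to u$ in $\Y_0$.
\end{proof}

\subsection{The relative energy and its first variation}

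Write $A=I+A_1+B$, where $A_1=(\dv\psi)I-\nabla\psi-\nabla\psi^T$ and
$B=O(|\nabla\psi|^2)$. For $(u,\sigma)\in\Y$ with $\|Du\|<\delta_0$, let $v$
solve \eqref{veq} and set
\[
W(u,\sigma)=\frac12\int A\nabla v\cdot\nabla v
-\frac12\int B\nabla\bphi\cdot\nabla\bphi-\rho\int\bphi\det\nabla\psi .
\]
The energy of a state is
\begin{equation}\label{E}
E=W(u,\sigma)+\int\tom\,\bphi_\gamma .
\end{equation}
Formally, $E$ is the difference of kinetic energies
$\frac12\int(A\nabla\tphi\cdot\nabla\tphi-|\nabla\bphi_\gamma|^2)$, with constants
and the terms linear in $\nabla\psi$ removed. All integrals in $W$ and $E$
converge absolutely. By \eqref{grad} and \eqref{wente}, $A\in L^\infty$,
$B\in L^1$ and $F\in\dot H^{-1}$ are smooth functions of $(u,\sigma)\in\Y$.
Hence so are $v\in\dot H^1$ and $W$.

\begin{proposition}\label{var}
For any state, the vectors $p_n:=\nabla v(n)$ satisfy $V_n=p_n^\perp$ and
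\begin{equation}\label{pn}
\|p\|_{\ell^2}^2\le C\big(N^2+\|\gamma\|_{\ell^2}^2
+\|\omega\|_{L^1}\|\omega\|_{L^\infty}\big).
\end{equation}
Let $h\in\ell^2$, and let $\tau\in L^2$ have compact support and mean zero. The
derivative of $E$ with respect to $(u,\tom)$ in the direction $(h,\tau)$ is
\begin{equation}\label{dE}
\delta E=\sum_n\Gamma_n\,h_n\cdot p_n+\int\omega\,\xi\cdot\nabla\varphi
+\int\tphi\,\tau,\qquad \xi:=\Big(\sum_nh_n\chi_n\Big)\circ X^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $R_n=\varphi-\Gamma_nG(\cdot-z_n)$. As $X$ is a translation on $D_n$,
\eqref{exp} gives $\nabla R_n(z_n)=p_n$, so $V_n=p_n^\perp$. On $D_n$ we have
$-\Delta v=\tom+\gamma_n\beta(\cdot-n)$. Splitting $v$ there into a Newtonian
potential and a harmonic function gives
\[
|p_n|\le C\big(\|\nabla v\|_{L^2(D_n)}+|\gamma_n|
+\|\omega\|_{L^\infty}^{1/2}\|\tom\|_{L^1(D_n)}^{1/2}\big),
\]
and \eqref{pn} follows.

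Both sides of \eqref{dE} are thus continuous in $h\in\ell^2$, and we may assume
that $h$ has finite support. Let $\eta=\sum h_n\chi_n$. By \eqref{veq}, the
variation of $\frac12\int A\nabla v\cdot\nabla v$ is
\[
\langle\delta F,v\rangle-\frac12\int\delta A\nabla v\cdot\nabla v
=-\int\delta A\nabla\bphi\cdot\nabla v+\int(\tau-\rho\,\delta J)v
-\frac12\int\delta A\nabla v\cdot\nabla v .
\]
Also $\delta B=\delta A-\delta A_1$ and $\delta\det\nabla\psi=\delta J-\dv\eta$.
The terms linear in $\nabla\eta$ cancel:
\[
\frac12\int\delta A_1\nabla\bphi\cdot\nabla\bphi+\rho\int\bphi\dv\eta=0,
\]
because $\nabla\chi_n$ is odd about $n$, while $\bphi$ and
$\nabla\bphi\otimes\nabla\bphi$ are even. Collecting the remaining terms,
\[
\delta E=-\frac12\int\delta A\nabla\tphi\cdot\nabla\tphi-\rho\int\tphi\,\delta J
+\int\tphi\,\tau .
\]

The varied map is $(\mathrm{id}+\eps\xi)\circ X$. In the variable $X(x)$ the
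first two terms therefore add up to $\int T:\nabla\xi$, where
\[
T=\nabla\varphi\otimes\nabla\varphi-\big(\tfrac12|\nabla\varphi|^2+\rho\varphi\big)I .
\]
Away from the vortices, $\dv T=(\Delta\varphi-\rho)\nabla\varphi=-\omega\nabla\varphi$.
Near $z_n$ we have $\xi=h_n$. On the circle $|x-z_n|=r$ with outer normal $\nu$
we have $\nabla\varphi=-\Gamma_n\nu/(2\pi r)+\nabla R_n$, so
$\oint T\nu\to-\Gamma_np_n$ as $r\to0$. Integrating by parts outside these
circles gives \eqref{dE}.
\end{proof}

\subsection{Coercivity estimate}

\begin{proposition}\label{coer}
There is $\delta_1\in(0,\delta_0)$ such that, for $(u,\sigma)\in\Y$ with
$\|Du\|\le\delta_1$,
\begin{equation}\label{coereq}
cN^2-C\|\sigma\|_{L^2}^2\le W(u,\sigma)\le CN^2 .
\end{equation}
Moreover, $W(\cdot,0)$ is convex on a ball about $0$ in $\Y_0$.
\end{proposition}

\begin{proof}
Let $A_2$ be the part of $B$ that is quadratic in $\nabla\psi$, and set
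\begin{gather*}
F_1=\dv(A_1\nabla\bphi)+\sigma-\rho\dv\psi,\qquad N_1(u,\sigma)=\|Du\|+\|F_1\|_{-1},\\
W_2(u,\sigma)=\frac12\|F_1\|_{-1}^2-\frac12\int A_2\nabla\bphi\cdot\nabla\bphi
-\rho\int\bphi\det\nabla\psi .
\end{gather*}
Thus $N_1$ is a seminorm on $\Y$, equivalent on $\Y_0$ to the norm, and $W_2$ is
a quadratic form bounded by $CN_1^2$. By \eqref{grad} and \eqref{wente},
$\|F-F_1\|_{-1}\le C\|Du\|^2$. By the Dirichlet principle,
$\int A\nabla v\cdot\nabla v=(1+O(\|Du\|))\|F\|_{-1}^2$. Hence $N_1$ is
comparable to $N$, and
\begin{equation}\label{cubic}
|W-W_2|\le C\|Du\|\,N^2 .
\end{equation}
This gives the upper bound. For the lower bound it suffices to show
\begin{equation}\label{W2}
W_2(u,\sigma)\ge cN_1(u,\sigma)^2-C\|\sigma\|_{L^2}^2\qquad\text{on }\Y .
\end{equation}

Suppose first that $\sigma=0$ and $u$ has finite support. By \eqref{dE} and
\eqref{lin}, $\frac d{d\eps}W(\eps u,0)=2\eps H(u)+O(\eps^2)$. Comparing with
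\eqref{cubic} gives $W_2(u,0)=H(u)$. Corollary \ref{Hpos} and Lemma \ref{dense}
now yield $W_2(u,0)\ge c\|Du\|^2$ on $\Y_0$. Since
$\frac12\|F_1\|_{-1}^2\le W_2+C\|Du\|^2$, we obtain
\begin{equation}\label{W20}
W_2(u,0)\ge cN_1(u,0)^2\qquad\text{on }\Y_0 .
\end{equation}
The Hessian of the smooth function $W(\cdot,0)$ is thus coercive at $0$, and
hence near $0$. This proves the convexity.

For general $\sigma$ we remove the displacement that screens it. Using Riesz
transforms, choose a vector field $f$ with $\rho\dv f=\sigma$ and
$\|\nabla f\|_{L^2}\le C\|\sigma\|_{L^2}$. Let $u'_n$ be the mean of $f$ over
$n+Q$, and let $\psi'=\sum u'_n\chi_n$. By Poincar\'e's inequality on bounded
unions of cells,
\[
\|Du'\|+\|\psi'-f\|_{L^2}\le C\|\sigma\|_{L^2}.
\]
Since $\sigma-\rho\dv\psi'=\rho\dv(f-\psi')$, it follows that
$(u',\sigma)\in\Y$ and $N_1(u',\sigma)\le C\|\sigma\|_{L^2}$. So $u''=u-u'$ lies
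in $\Y_0$. Expanding $W_2$ at $(u'',0)+(u',\sigma)$ and using \eqref{W20},
\[
W_2(u,\sigma)\ge cN_1(u'',0)^2-CN_1(u'',0)\|\sigma\|_{L^2}-C\|\sigma\|_{L^2}^2 .
\]
Young's inequality and the bound
$N_1(u,\sigma)\le N_1(u'',0)+C\|\sigma\|_{L^2}$ give \eqref{W2}.
\end{proof}

\section{Nonlinear stability}\label{s:nonlin}

We argue for $t\ge0$; negative times are treated in the same way.

\subsection{Short-time existence and conservation of energy}

\begin{proposition}\label{local}
Every state is the initial value of a unique regular solution on some time
interval. Along it, $N$ is continuous, and $E$ and the $L^q$ norms of
$\omega_\pm$ are constant.
\end{proposition}

\begin{proof}
Let $M=\int\omega^0$ and $u=u^0+w$, with $w$ small in $\ell^2$. The function
$\tom^0-M\beta$ has compact support and mean zero, so
$(u,\beta_\gamma+M\beta)\in\Y$. Let $v_*[w]$ be the corresponding solution of
\eqref{veq}, and $U_*[w]$ its velocity field. This is the field of Lemma
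\ref{pert} for the continuous vorticity $M\beta(\cdot-z_0)$. For each $k$, the
data $A\in W^{k,\infty}$ and $F\in\dot H^{-1}\cap H^k$ depend smoothly on $w$. By
elliptic regularity, so does $\nabla v_*[w]\in H^k$. Hence
$w\mapsto(\nabla v_*[w](n))_n$ is smooth from $\ell^2$ to $\ell^2$, and
$U_*[w](x)$ is smooth in $(w,x)$ away from the vortices.

If $\omega$ satisfies (H2) and $\int\omega=M$, then
$U':=K*(\omega-M\beta(\cdot-z_0))$ lies in $L^2$. So (H3) holds, with
\begin{equation}\label{split}
U=U_*[w]+U',\qquad V_n=\nabla^\perp v_*[w](n)+U'(z_n).
\end{equation}
Thus $U=K*\omega+U_e[w]$, where $U_e[w]$ is divergence-free and smooth in
$(w,x)$ away from the vortices. For short times we may cut off its stream
function outside a neighborhood of $\supp\omega^0$ that contains no vortex.

In terms of the particle trajectory map $\Phi$, the system becomes
\[
\Phi_t=\int K(\Phi-\Phi(y))\,\omega^0(y)\,dy+U_e[w]\circ\Phi,\qquad\dot w_n=V_n ,
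\]
with $\omega=\omega^0\circ\Phi^{-1}$. The integral term is a locally Lipschitz
function of the diffeomorphism $\Phi$ in the $C^{1,1/2}$ topology
\cite[Ch.~4]{MB}, and $U_e[w]\circ\Phi$ is locally Lipschitz in $(w,\Phi)$. The
quantity
\[
U'(z_n)=\int K(z_n-\Phi(y))\,\omega^0(y)\,dy-M(K*\beta)(z_n-z_0)
\]
is smooth in $(w,\Phi)$, because $\Phi(\supp\omega^0)$ avoids the vortices. The
leading terms cancel for large $n$, so that it and its first derivatives are
$O((1+|n|)^{-2})$. It is therefore Lipschitz with values in $\ell^2$. Picard's
theorem gives existence and uniqueness. The flow preserves area, so the norms
of $\omega_\pm$ are constant.

Locally in time, $\tom(t)-\tom^0$ is a $C^1$ curve of mean-zero $L^2$ functions
supported in a fixed ball. So $(u,\sigma)$ is $C^1$ in $\Y$, $N$ is continuous,
and we may apply \eqref{dE} with $h=\dot u$ and $\tau=\tom_t$. Here
$\tom_t=J\,(\omega_t+\dv(\omega\xi))\circ X$ and $U\cdot\nabla\varphi=0$, so
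\[
\int\tphi\,\tom_t=\int\omega\,(U-\xi)\cdot\nabla\varphi
=-\int\omega\,\xi\cdot\nabla\varphi .
\]
We conclude that
\begin{equation}\label{dEdt}
\frac{dE}{dt}=\sum_n\Gamma_n\,\dot z_n\cdot p_n ,
\end{equation}
which vanishes since $\dot z_n=p_n^\perp$.
\end{proof}

\subsection{Continuation estimate}

\begin{lemma}\label{cont}
Let a regular solution satisfy $N\le\delta_1$ on $[0,T)$, with
$\supp\omega^0\subset B(0,R)$. Then
\begin{equation}\label{supp}
\supp\omega(t)\subset B\big(0,R+1+C(1+\|\omega^0\|_{L^\infty})t\big).
\end{equation}
If $T<\infty$, the solution extends beyond $T$.
\end{lemma}

\begin{proof}
Let $L=C(1+\|\omega^0\|_{L^\infty})$. On any unit disc, subtract from $U$ the
terms $\Gamma_nK(\cdot-z_n)$ of the boundedly many vortices in that disc. The
remainder is divergence-free, and its $L^2$ norm and its curl are bounded by
$L$. After enlarging $C$, it is bounded and log-Lipschitz with constant $L$ on
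the concentric disc of radius $\frac12$. In particular $|\dot z_n|\le L$, and
$|U|\le CL$ at any fixed distance from the vortices.

Let $x(t)$ be a particle path in $\supp\omega$. The point
\[
x-\sum_n\theta(x-z_n)(x-z_n)
\]
lies within $\frac14\|\theta\|_\infty$ of $x$, and we may take $|\theta|\le1$. It
equals $z_n$ when $x$ is near $z_n$, so it moves with speed at most $CL$. This
gives \eqref{supp}. Next, as in \cite{MP}, $K(x-z_n)$ is orthogonal to $x-z_n$.
Hence $r=|x-z_n|$ obeys $|\dot r|\le Lr(1+|\log r|)$ while $r\le\frac14$. So
$\supp\omega$ stays at a positive distance from the vortices on $[0,T)$ when
$T<\infty$.

By \eqref{pn}, $w(t)$ converges in $\ell^2$ as $t\to T$, and
$\|Du\|\le\delta_1<\delta_0$. Thus $U_e[w]$ is bounded with all its derivatives
near $\supp\omega$. Since $\|\omega\|_{L^\infty}$ is constant, the usual
logarithmic estimate for $\nabla K*\omega$ \cite[Ch.~4]{MB} bounds $\Phi$ and
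$\Phi^{-1}$ in $C^{1,1/2}$ up to time $T$. The solution therefore continues.
\end{proof}

\subsection{Continuous induction}

\begin{lemma}\label{claim}
As long as a regular solution satisfies $N\le\delta_1$,
\begin{equation}\label{key}
N(t)^2\le C\Big(E_0+\int\omega_-(x,t)\,\lambda(x,t)\,dx\Big).
\end{equation}
\end{lemma}

\begin{proof}
On $D_n$ we have $\bphi_\gamma=\Gamma_nG(\cdot-n)+O(1)$, with $\Gamma_n\ge\frac12$
and $|X(x)-z_n|=|x-n|$. Off these discs, $\bphi_\gamma$ and $\lambda\circ X$ are
bounded. Therefore $-C\le\bphi_\gamma\le C\lambda\circ X$. By \eqref{E} and
\eqref{coereq} this gives $E(0)\le CE_0$. It also gives
\[
\int\tom\,\bphi_\gamma\ge-C\|\omega\|_{L^1}-C\int\omega_-\lambda .
\]
By the conservation laws,
$\|\omega\|_{L^1}+\|\sigma\|_{L^2}^2\le CE_0$ at all times. Hence
\[
cN^2\le W+C\|\sigma\|_{L^2}^2=E(0)-\int\tom\,\bphi_\gamma+C\|\sigma\|_{L^2}^2
\le CE_0+C\int\omega_-\lambda .\qedhere
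\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $\omega_-\equiv0$. If $\eps_0$ is small, then $N(0)\le\delta_1/2$, and
\eqref{key} improves the bound $N\le\delta_1$ to $N\le CE_0^{1/2}\le\delta_1/2$.
Since $N$ is continuous, this bound holds throughout the interval of existence.
By Lemma \ref{cont}, the solution is global. Estimate \eqref{stab} follows from
Lemma \ref{pert}, and \eqref{vel} from \eqref{pn}.
\end{proof}

\section{Sign-changing vorticity and mutual friction}

\begin{proof}[Proof of Theorem \ref{signed}]
Suppose that $N\le\delta_1$ up to a time $t\le T$. By \eqref{supp}, at most
$k:=C(R+T)^2$ vortices lie within distance one of $\supp\omega(t)$. For
$0<s\le1$ we have
\[
\log_+\frac1r\le\log\frac1s+\log_+\frac sr,\qquad
\int_{\R^2}\log_+\frac s{|x|}\,dx=\frac{\pi s^2}2 .
\]
Since $|\omega|\le1$ and $\int\omega_-=\mu$, the choice $s^2=\mu/k$ gives
\[
\int\omega_-\lambda\le\mu+\mu\log\frac1s+\frac{\pi ks^2}2
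\le C\mu\log\frac{R+T}\mu .
\]
By \eqref{key}, $N(t)^2\le CE_T$. The continuous induction now closes on
$[0,T]$ exactly as above. The last assertion follows from $R+T\le R(1+T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{friction}]
Here $E=W(u,0)$, which we write as $W(u)$, and \eqref{fr} reads
$\dot u=p^\perp-\alpha p$. By the proof of Proposition \ref{local}, this is a
smooth differential equation for $u-u^0\in\ell^2$. By \eqref{dEdt},
\[
\frac d{dt}W(u)=-\alpha\|p\|_{\ell^2}^2 .
\]
Proposition \ref{coer} and continuous induction give $N(t)\le CN(0)$, and
\eqref{pn} then gives global existence. If $\eps_0$ is small, the orbit stays in
the ball of $\Y_0$ on which $W$ is convex.

Since $\int_0^\infty\|p\|_{\ell^2}^2\,dt<\infty$, there are times $t_j\to\infty$
with $t_j^{1/2}\|p(t_j)\|_{\ell^2}\to0$. By the Cauchy--Schwarz inequality,
$\|u(t)-u^0\|_{\ell^2}\le C_\alpha t^{1/2}$. Given a small $\eps>0$, Lemma
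\ref{dense} provides $h\in\ell^2$ such that $u'=u^0-h$ has norm at most $\eps$
in $\Y_0$. As $u(t)-u'\in\ell^2$, convexity and \eqref{dE} give
\[
W(u(t))\le W(u')+\sum_np_n(t)\cdot(u_n(t)-u'_n)
\le C\eps^2+\|p(t)\|_{\ell^2}\big(\|h\|_{\ell^2}+C_\alpha t^{1/2}\big).
\]
Take $t=t_j$, let $j\to\infty$, and then let $\eps\to0$. Since $W(u(t))$ is
nonnegative and nonincreasing, it tends to zero. By \eqref{coereq} and Lemma
\ref{pert}, so does $d(t)$.
\end{proof}

\end{document}
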